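\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ham}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bc}{\mathbf c}
\newcommand{\eqd}{\overset{d}{=}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Classification of Gibbsian line ensembles]{Classification of Gibbsian line ensembles with exponential interaction Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the line ensembles on $\N\times\R$ that have the $\Ham$-Brownian Gibbs property with $\Ham(x)=e^x$ and whose curves grow subexponentially in absolute value. An extremal ensemble is determined, up to a translation of the plane, by the asymptotic slopes of its curves and one number $\gamma\ge0$. Up to an independent translation, its top curve is the free energy of a continuum directed polymer of length $\gamma$ followed by one O'Connell--Yor layer for each finite slope. Infinitely many slopes may be finite. We assume no stationarity, no parabolic shape and no exact formula.

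As an application, we construct the ensembles with finitely many finite slopes and show that they are extremal. We also show that every such polymer with infinitely many layers in both directions is the top curve of a Gibbsian line ensemble.
\end{abstract}
\maketitle

\section{Introduction}

Many models in the Kardar--Parisi--Zhang (KPZ) universality class appear as the top curve of a family of random curves that is invariant under resampling. At zero temperature the basic example is the parabolic Airy line ensemble \cite{CH14}, whose curves are locally Brownian bridges conditioned to avoid one another. At positive temperature, avoidance is replaced by the soft penalty $\exp(-\sum_k\int e^{\cL_{k+1}-\cL_k})$. This is the $\Ham$-Brownian Gibbs property with $\Ham(x)=e^x$. It holds for the line ensemble of the O'Connell--Yor polymer \cite{OC} and for the KPZ line ensemble \cite{CH16}, whose top curve is the narrow wedge solution of the KPZ equation.

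Wu \cite{Wu} showed that the same property survives in the limit of a broad class of discrete Gibbsian line ensembles, including the log-gamma line ensemble under weak noise scaling. A compactness theorem of this kind gives the Gibbs property of a limit and a rough shape for its top curve. To identify the limit, one needs to know which ensembles have the Gibbs property.

At zero temperature, Aggarwal and Huang \cite{AH} proved that a Brownian Gibbsian line ensemble with an approximately parabolic top curve is the Airy line ensemble, up to an independent affine shift. There are also the Airy wanderer line ensembles \cite{Di24}, some of whose curves are asymptotically linear. They come from the last passage model of Borodin and P\'ech\'e \cite{BP}. Aggarwal and Huang ask for a full classification, and speculate that every ensemble is a limit of that model. At positive temperature, Dimitrov \cite{Di22} proved that an ensemble is determined by the law of its top curve, which leaves open what that law can be. Continuum polymers with finitely many extra O'Connell--Yor layers were studied in \cite{BCF,TV}.

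In this paper we answer the classification question at positive temperature, for ensembles that satisfy $\log(1+|\cL_k(t)|)=o(|t|)$ for each $k$. Theorem~\ref{thm:main} says the following about an extremal ensemble.
\begin{enumerate}
\item Each curve has slopes $a_k$ at $+\infty$ and $b_k$ at $-\infty$, possibly infinite. Up to an independent translation, the top curve is the free energy of an explicit polymer built from the finite slopes and one number $\gamma\ge0$.
\item The slopes and $\gamma$ determine the whole ensemble up to a deterministic translation.
\end{enumerate}
Theorem~\ref{thm:exist} is a converse. We do not remove the growth assumption. We also do not decide which parameters occur when infinitely many slopes are finite on one side and only finitely many on the other.

The result has a deterministic ancestor. Without noise, the Gibbs property becomes a Toda equation, which is solved by Wronskians of P\'olya frequency functions. Schoenberg \cite{Sc} proved that such a function is a convolution of a Gaussian with one-sided exponentials. We do not use his theorem. Our strategy of removing the factors one at a time is modelled on the inversion theory of \cite{HW}.

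The main tool is a step that produces a new ensemble by placing an independent diffusion with drift $\theta$ in each gap of the old one. It is an infinite version of the interlacing dynamics of Warren \cite{Wa} and O'Connell \cite{OC}, and of the duality in \cite{AOW}. With $\theta=a_1$ it removes the first slope. Once the slopes are gone, we apply it about $s\theta^2$ times with $\theta$ very negative, which runs the KPZ equation backwards for time $s$. The difficulty is that each step adds a curve on top, and these curves might fall onto the rest of the ensemble. We control them by first inserting a few curves whose exponential moments are known exactly, through an identity of Rains type \cite{Ra,EJS}. Two inserted curves justify running the equation backwards. Four of them show that what remains at the end is a narrow wedge.

\subsection*{Notation}
Brownian motions are standard and two-sided. We write $\psi=\Gamma'/\Gamma$. A function is identified with the measure that has it as density. Random measures on $\R$ converge in law for the vague topology, and paths converge locally uniformly. The constants $c,C$ may change from line to line.

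\subsection*{Outline}
Section~\ref{sec:2} gives the definitions and the main results. Section~\ref{sec:3} proves Theorem~\ref{thm:main} from two key propositions, which are proved in Section~\ref{sec:4}. Section~\ref{sec:5} proves Theorem~\ref{thm:exist}. Appendix~\ref{app} contains the facts about Brownian queues that we need.

\section{Gibbsian line ensembles and the main result}\label{sec:2}

\subsection{Basics about line ensembles}

\begin{definition}
A \emph{Gibbs ensemble} is a random continuous function $\cL:\N\times\R\to\R$ with the following property. Let $k_1\le k_2$ and $t_0<t_1$. Given $\cL$ outside the box $\{k_1,\dots,k_2\}\times(t_0,t_1)$, the law of $\cL$ inside has density proportional to
\[
\exp\Big(-\sum_{k=k_1-1}^{k_2}\int_{t_0}^{t_1}e^{\cL_{k+1}(t)-\cL_k(t)}\,dt\Big)
\]
with respect to independent Brownian bridges. Here $\cL_0=+\infty$. The ensemble is \emph{extremal} if its law is an extreme point of the set of such laws.
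\end{definition}

The Gibbs property is preserved by the reflection $t\mapsto-t$ and by adding one linear function to all curves. It is also preserved by the \emph{translations} $\cL_k(t)\mapsto\cL_k(t-\tau)+\xi$. We use three known facts.
\begin{itemize}
\item[(F1)] Every Gibbs law is a unique mixture of extremal ones. An extremal law has trivial tail $\sigma$-field, so it is the almost sure limit of its conditional laws in growing boxes \cite[Chapter 7]{Ge}, \cite{Dy}.
\item[(F2)] The conditional law in a box is stochastically increasing in the boundary data \cite[Lemmas 2.6 and 2.7]{CH16}.
\item[(F3)] Two Gibbs ensembles whose top curves have the same law have the same law \cite{Di22}.
\end{itemize}

\subsection{O'Connell--Yor layers}
For a measure $\rho$ on $\R$ and a Brownian motion $\beta$, define
\[
(T_a\rho)(t)=\int_{(-\infty,t]}e^{a(t-u)+\beta(t)-\beta(u)}\rho(du),\qquad
(\bar T_b\rho)(t)=\int_{[t,\infty)}e^{b(t-u)+\beta(t)-\beta(u)}\rho(du).
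\]
We call these operators \emph{layers}. Each layer has its own Brownian motion, independent of the measure it acts on. The \emph{centred layers} are
\[
(\hat T_c\rho)(t)=
\begin{cases}
e^{\psi(|c|)}\,(T_c\rho)(t+\psi'(|c|)),&c<0,\\
e^{\psi(c)}\,(\bar T_c\rho)(t-\psi'(c)),&c>0.
\end{cases}
\]

Let $\cZ^\gamma$ be the solution at time $\gamma$ of the stochastic heat equation $\partial_\gamma\cZ=\frac12\partial_t^2\cZ+\cZ\dot{\mathcal W}$ started from $\cZ^0=\delta_0$. The O'Connell--Yor partition function is $Z_n=T_0^n\delta_0$. For fixed $s>0$, the ratio $Z_n/\E Z_n$ evaluated at $\sqrt{sn}+t$ converges in finite-dimensional distributions to the stationary process $\cZ^s(t)/\E\cZ^s(t)$; see \cite{Ni} and \cite[Section 3]{CH16}. The means are gamma densities, and computing their limit gives
\begin{equation}\label{eq:nica}
\hat T_\theta^{\,n}\delta_0\longrightarrow e^{s/24}\cZ^s\qquad\text{as }n\to\infty,\quad\theta=-\sqrt{n/s}.
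\end{equation}

Let $\gamma\ge0$. Let $\bc=(c_i)$ be a finite or infinite list of nonzero reals with $|c_i|$ nondecreasing and $\sum c_i^{-2}<\infty$. The polymer in our theorem is the limit in law
\begin{equation}\label{eq:model}
\cZ^{\bc,\gamma}=\lim_M\hat T_{c_1}\cdots\hat T_{c_M}\cZ^\gamma .
\end{equation}
We check in Subsection~\ref{sec:est} that the limit exists.

We test random measures against Brownian paths. Let $B$ be an independent Brownian motion, and put
\[
h_{z',z}(t)=B(t)+z'\min(t,0)+z\max(t,0),\qquad h_z=h_{z,z}.
\]
Define
\[
W(\rho,h)=\log\int e^{-h}\,d\rho,\qquad v_\rho(z)=\E\, W(\rho,h_z),\qquad
G_\rho(z',z)=\E\, e^{(z-z')W(\rho,h_{z',z})}.
\]
The function $z\mapsto W(\rho,h_z)$ is convex, and hence so is $v_\rho$.

\subsection{Assumption on $\cL$ and the main result}
We call a Gibbs ensemble \emph{tempered} if it satisfies the following assumption.

\medskip\noindent\textbf{Assumption A.} For every $k$, almost surely $\log(1+|\cL_k(t)|)=o(|t|)$ as $|t|\to\infty$.\medskip

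By (F1) it suffices to classify the extremal tempered ensembles. Lemma~\ref{lem:reg} shows that these have deterministic \emph{right} and \emph{left slopes}
\[
a_k=\lim_{t\to+\infty}\frac{\cL_k(t)}t\in[-\infty,\infty),\qquad
b_k=\lim_{t\to-\infty}\frac{\cL_k(t)}t\in(-\infty,\infty],
\]
and that $\cdots\le a_2\le a_1<b_1\le b_2\le\cdots$. After subtracting a linear function we may assume that $a_1<0<b_1$.

\begin{theorem}\label{thm:main}
Let $\cL$ be an extremal tempered Gibbs ensemble with $a_1<0<b_1$, and let $v=v_{e^{\cL_1}}$.
\begin{enumerate}
\item The finite terms of $(a_k)$ and $(b_k)$ can be arranged in a list $\bc$ of nondecreasing modulus, and $\sum c_i^{-2}<\infty$. The number
\[
\gamma=v''(0)+\sum_i\psi''(|c_i|)
\]
is nonnegative, and it is positive if $\bc$ is a finite list. There is a random pair $(\tau,\xi)$, independent of $\cZ^{\bc,\gamma}$, such that
\[
e^{\cL_1}\eqd e^{\xi}\cZ^{\bc,\gamma}(\,\cdot-\tau).
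\]
\item Any other extremal tempered Gibbs ensemble with the same slopes and the same $\gamma$ has the law of a deterministic translate of $\cL$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exist}
Let $\bc$ and $\gamma$ be as in \eqref{eq:model}. In each of the following cases there is a tempered Gibbs ensemble $\cL^{\bc,\gamma}$ whose top curve is $\log\cZ^{\bc,\gamma}$.
\begin{enumerate}
\item The list $\bc$ is finite and $\gamma>0$. In this case $\cL^{\bc,\gamma}$ is extremal and its finite slopes are the $c_i$.
\item The list $\bc$ has infinitely many terms of each sign, and $\gamma\ge0$.
\end{enumerate}
In both cases, an extremal tempered ensemble with parameters $(\bc,\gamma)$ is a deterministic translate of $\cL^{\bc,\gamma}$.
\end{theorem}

For the empty list, $\cL^{\bc,\gamma}$ is the KPZ line ensemble at time $\gamma$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:3}

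\subsection{Two key propositions}
The first proposition removes a slope. By reflection it also removes a finite left slope $b_1$, with $\bar T_{b_1}$ in place of $T_{a_1}$.

\begin{proposition}\label{pro:1}
Let $\cL$ be an extremal tempered Gibbs ensemble with $a_1>-\infty$. There is an extremal tempered Gibbs ensemble $\cL'$, with right slopes $a_2,a_3,\dots$ and left slopes $b_1,b_2,\dots$, such that $e^{\cL_1}\eqd T_{a_1}e^{\cL'_1}$.
\end{proposition}

The second identifies what is left when the slopes have been removed. The sequence in it is allowed to be constant.

\begin{proposition}\label{pro:2}
Let $\cL^M$ be extremal tempered Gibbs ensembles whose first slopes satisfy $a_1^M\to-\infty$ and $b_1^M\to\infty$. Put $\rho_M=e^{\cL^M_1}$. Suppose that $W(\rho_M,h_0)$ is tight and that $v_{\rho_M}(z)$ has a finite limit $v(z)$ for every $z\in\R$.

Then $v(z)-\gamma z^2/2$ is affine for some $\gamma\ge0$. Along a subsequence, $\rho_M\to e^\xi\cZ^\gamma(\,\cdot-\tau)$, where $(\tau,\xi)$ is independent of $\cZ^\gamma$, and $\int e^{y|t|}d\rho_M$ is tight for every $y$.
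\end{proposition}

\subsection{Estimates for Gibbs ensembles and layers}\label{sec:est}
For an extremal ensemble we write $m_k=\E\cL_k$ and $S_k=m_1+\dots+m_k$.

\begin{lemma}\label{lem:reg}
Let $\cL$ be an extremal Gibbs ensemble.
\begin{enumerate}
\item Each $\cL_k(t)$ has a log-concave law. The increments of $\cL_k-m_k$ are dominated in the convex order by those of a Brownian motion.
\item As distributions, $-S_k''=\E e^{\cL_{k+1}-\cL_k}\ge e^{m_{k+1}-m_k}$.
\item If $\cL$ is tempered, the slopes exist, are deterministic, and are ordered as stated above. Almost surely, for each $k$ and $\varepsilon>0$ and all large $|t|$,
\begin{equation}\label{eq:reg}
\cL_{k+1}(t)\le\cL_k(t)+\varepsilon|t|,\qquad
\sup_{|u-t|\le e^{-\varepsilon|t|}}|\cL_k(u)-\cL_k(t)|\le1 .
\end{equation}
\end{enumerate}
\end{lemma}

By (F1), \eqref{eq:reg} holds for every tempered Gibbs ensemble. The use of log-concavity in (1) follows \cite{Wu2}, and the identity in (2) is the integration by parts of \cite{DS}.

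\begin{proof}
(1) The conditional law in a box is a Gaussian measure times a log-concave function. Its marginals are log-concave by Pr\'ekopa's theorem. By Harg\'e's inequality \cite{Ha}, after centring it is dominated in the convex order by the centred Gaussian measure. Increments of a centred bridge are in turn dominated by Brownian increments. These properties pass to the limit in (F1), because weak convergence of log-concave laws implies convergence of the means.

(2) Let $\varphi$ be smooth with compact support. Add $\epsilon\varphi$ to the top $k$ curves and differentiate the conditional density at $\epsilon=0$. This gives $\int\varphi''S_k+\int\varphi\,\E e^{\cL_{k+1}-\cL_k}=0$. The inequality is Jensen's.

(3) By (1), $\cL_k-m_k=o(|t|)$ almost surely. Hence $|S_k|\le e^{o(|t|)}$, and concavity gives $|S_k'|\le e^{o(|t|)}$. Integrate (2) over an interval of length $e^{-o(|t|)}$ on which $m_k$ and $m_{k+1}$ vary by at most $1$. We get $m_{k+1}\le m_k+o(|t|)$. Since $S_k(t)/t$ has limits at $\pm\infty$, induction on $k$ gives the existence and order of the slopes. We have $a_1<b_1$ because $S_1$ is strictly concave. The second bound in \eqref{eq:reg} follows from (1) and the Borel--Cantelli lemma.
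\end{proof}

For $c\ne0$ and $z$ on the same side of $c$ as $0$, let $\phi_c(z)$ be $-\operatorname{sgn}(c)\log\Gamma(|c-z|)$ minus its Taylor polynomial of degree two at $0$. Thus
\[
\phi_c'''(z)=\psi''(|c-z|)\le-|c-z|^{-2}.
\]
For a product $\bT$ of layers, put $(\bT^*h)(t)=-W(\bT\delta_t,h)$. Then $W(\bT\rho,h)=W(\rho,\bT^*h)$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:layers}
Let $\bT=\hat T_{c_1}\cdots\hat T_{c_M}$ and $|z|,|z'|<\min_i|c_i|$.
\begin{enumerate}
\item The path $\bT^*h_z$ has the increments of $h_z$, and $\E(\bT^*h_z)(0)=\sum_i\phi'_{c_i}(z)$. In particular $v_{\bT\rho}=v_\rho-\sum_i\phi_{c_i}'$.
\item We have $G_{\bT\rho}(z',z)=G_\rho(z',z)\exp\sum_i\big(\phi_{c_i}(z')-\phi_{c_i}(z)\big)$. For any real $b$ and any $y,y'<b$,
\[
G_{\bar T_b\rho}(y',y)=G_\rho(y',y)\,\Gamma(b-y)/\Gamma(b-y').
\]
\item The variable $(\bT^*h_z)(0)$ has exponential tails, uniformly when $z$ and $\sum c_i^{-2}$ are bounded and $\min|c_i|-|z|$ is bounded below. For fixed $z$, if $\sum c_i^{-2}\to0$, then $\bT^*h_z-h_z\to0$ in probability.
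\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:test}
Let $y>0$, and let $\rho_n$ be random measures such that $W(\rho_n,h_{\pm y})$ are tight.
\begin{enumerate}
\item The variables $\int e^{y'|t|}d\rho_n$ are tight for $y'<y$. Hence $\rho_n\to\rho$ along a subsequence. Let $|z|<y$, and let $(h,g_n)$ be pairs of paths, independent of $\rho_n$, that converge in law to $(h,g)$. If each $g_n$ has the increments of $h_z$, then $(h,W(\rho_n,g_n))\to(h,W(\rho,g))$ in law along this subsequence.
\item The law of $(h_0,W(\rho,h_0))$ determines the law of $\rho$, among random measures with $\int e^{y'|t|}d\rho<\infty$ for some $y'>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\sup_t(|B(t)|-\varepsilon|t|)<\infty$ for each $\varepsilon>0$.

For (2), the given law determines $\E\exp(-u\int e^{-g}d\rho)$ for all $u>0$ and Wiener-almost every $g$. Consider the continuous paths with $g(0)=0$ and $g=o(|t|)$, with the norm $\sup|g|/(1+|t|)$. The expectation is continuous on this space, and Wiener measure has full support in it. So the expectation is determined for every bounded $g$. Taking $ue^{-g}=f+1/n$ gives the Laplace functional of $\rho$ at any compactly supported continuous $f\ge0$.
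\end{proof}

We can now justify \eqref{eq:model}. By Lemma~\ref{lem:layers}(3), the paths
\begin{equation}\label{eq:gM}
g_M=(\hat T_{c_1}\cdots\hat T_{c_M})^*h_0
\end{equation}
are Cauchy in probability. Call the limit $g_\infty$. Lemmas~\ref{lem:layers} and~\ref{lem:test} show that the measures in \eqref{eq:model} are tight. Every subsequential limit $\rho$ satisfies $(h_0,W(\rho,h_0))\eqd(h_0,W(\cZ^\gamma,g_\infty))$, so the limit is unique.

The last estimate compares $W$ with a deterministic function. For an extremal ensemble put $\rho=e^{\cL_1}$, $\zeta=\cL_1(0)-m_1(0)$, and
\[
V(z)=\log\int e^{m_1(t)-zt}dt,\qquad
\omega_\delta(z)=\log2+\max_\pm V(z\pm\delta)-V(z).
\]

\begin{lemma}\label{lem:conc}
Let $[z-\delta,z+\delta]\subset(a_1,b_1)$ and $|z'-z|\le\delta/2$. Then $V(z)\le v_\rho(z)<\infty$. There is a variable $\Xi\ge0$ with $\E e^{\delta\Xi/4}\le8$ such that
\begin{equation}\label{eq:conc}
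\log\int e^{m_1-zt-\delta|t|}dt-\Xi\ \le\ W(\rho,h_{z',z})-\zeta\ \le\ \log\int e^{m_1-zt+\delta|t|}dt+\Xi .
\end{equation}
Both logarithms are within $\omega_\delta(z)$ of $V(z)$.

Consider a family of extremal ensembles for which $v_\rho$ is uniformly bounded on a neighbourhood of $0$ and $W(\rho,h_0)$ is tight. Then $V$ is uniformly bounded on a neighbourhood of $0$, and $\E e^{\epsilon_0|\zeta|}$ is uniformly bounded for some $\epsilon_0>0$.
\end{lemma}

\begin{proof}
Take $\Xi=\sup_t\big(|\cL_1(t)-m_1(t)-\zeta-B(t)|-\delta|t|/2\big)$. Then \eqref{eq:conc} is immediate. By Lemma~\ref{lem:reg}(1), exponential moments of $\Xi$ are bounded by those of the maximum of four exponential variables of rate $\delta/2$. Jensen's inequality for the probability density $e^{m_1-zt-V(z)}$ gives $V\le v_\rho$. It also gives the lower estimate of the first logarithm. The upper estimate of the second is direct.

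For the family, $V\le v_\rho$ bounds $V$ from above. Taking expectations in \eqref{eq:conc} bounds $\max_\pm V(\pm\delta)$ from below. By convexity $V$ is bounded near $0$. Now \eqref{eq:conc} shows that $\zeta$ is tight. Tight log-concave laws have uniform exponential tails.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (1)}
Use Proposition~\ref{pro:1} and its reflection to remove any initial segments of the finite right and left slopes. Translate the remaining ensemble $\cL'$ so that the layers are centred. By Lemma~\ref{lem:layers}(1),
\[
v=v_{e^{\cL'_1}}-\sum\phi'_{c}
\]
near $0$, where the sum is over the removed slopes. Every term on the right is convex. Taking a second difference at $0$ gives $\sum c^{-2}\le C$, with $C$ independent of the segments. So the list $\bc$ exists and $\sum c_i^{-2}<\infty$.

Now remove $c_1,c_2,\dots$ in order. We obtain extremal tempered ensembles $\cL^M$ such that $\rho_M=e^{\cL_1^M}$ satisfies
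\[
e^{\cL_1}\eqd\hat T_{c_1}\cdots\hat T_{c_M}\rho_M,\qquad
\rho_M\eqd\hat T_{c_{M+1}}\cdots\hat T_{c_{M'}}\rho_{M'}\quad(M<M').
\]
If $\bc$ is finite, the sequence is constant from its last index on. By Lemma~\ref{lem:layers}, $W(\rho_M,h_0)$ is tight and $v_{\rho_M}(z)$ converges for each $z$. So Proposition~\ref{pro:2} applies. Let $\rho=e^\xi\cZ^\gamma(\,\cdot-\tau)$ be the subsequential limit that it provides.

Near $0$, the function $v+\sum_i\phi'_{c_i}-\gamma z^2/2$ is affine. This gives the formula for $\gamma$. If $\bc$ is finite, then $\rho$ has a density, so $\gamma>0$.

With $g_M$ as in \eqref{eq:gM}, Lemma~\ref{lem:test}(1) gives
\[
(h_0,W(e^{\cL_1},h_0))\eqd(h_0,W(\rho_M,g_M))\longrightarrow(h_0,W(\rho,g_\infty)).
\]
The measures $\hat T_{c_1}\cdots\hat T_{c_M}\rho$ give the same limit. They converge to $e^\xi\cZ^{\bc,\gamma}(\,\cdot-\tau)$, because layers commute in law with translations. Lemma~\ref{lem:test}(2) finishes the proof.\qed

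\subsection{Proof of Theorem \ref{thm:main} (2)}
Let $\cL$ and $\cL'$ have the same parameters, and use the same list $\bc$ for both. Let $(\tau,\xi)$ and $(\tau',\xi')$ be given by part (1). Translate $\cL$ by an independent copy of $(\tau',\xi')$, and translate $\cL'$ by an independent copy of $(\tau,\xi)$. The two resulting Gibbs ensembles have top curves with the same law. By (F3) they have the same law.

One of them is a mixture of translates of $\cL$, and the other is a mixture of translates of $\cL'$. All these translates are extremal. By the uniqueness in (F1), some translate of $\cL$ has the law of some translate of $\cL'$.\qed

\section{Proof of two key propositions}\label{sec:4}

\subsection{Proof of Proposition \ref{pro:1}}
Both propositions rest on the following interlacing step.

\begin{lemma}\label{lem:step}
Let $\lambda$ be a tempered Gibbs ensemble with deterministic slopes, and let $a_1<\theta\le b_1$. On an extension of the probability space there is a tempered Gibbs ensemble $\kappa=(\kappa_0,\kappa_1,\dots)$ with right slopes $a_1,a_2,\dots$, left slopes $\theta,b_1,b_2,\dots$, and the following properties.
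\begin{enumerate}
\item $e^{\kappa_0}=\bar T_\theta e^{\lambda_1}$.
\item There are independent Brownian motions $\beta_k$, independent of $\kappa$, such that
\begin{equation}\label{eq:fwd}
d\lambda_k=\big(\theta+e^{\kappa_k-\lambda_k}-e^{\lambda_k-\kappa_{k-1}}\big)dt+d\beta_k,\qquad k\ge1 .
\end{equation}
\item If $\theta<b_1$, then $\lambda_k$ is the minimal solution of \eqref{eq:fwd} on $\R$. In particular it is a function of $(\kappa_{k-1},\kappa_k,\beta_k)$. Moreover
\begin{equation}\label{eq:kill}
e^{\lambda_k(t)}=\int_{-\infty}^te^{\kappa_k(u)+\theta(t-u)+\beta_k(t)-\beta_k(u)}
\exp\Big(-\int_u^te^{\lambda_k-\kappa_{k-1}}\Big)du .
\end{equation}
\end{enumerate}
\end{lemma}

We call the last factor in \eqref{eq:kill} the \emph{killing}. Without it, \eqref{eq:kill} would read $e^{\lambda_k}=T_\theta e^{\kappa_k}$.

\begin{proof}
\emph{Step 1: construction.} Write $p_k=e^{\kappa_k-\lambda_k}$ and $q_k=e^{\lambda_{k+1}-\kappa_k}$, with $p_0=0$. Take independent Brownian motions $\tilde\beta_k$, independent of $\lambda$, and consider
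\begin{equation}\label{eq:bwd}
d\kappa_k=(\theta+p_k-q_k)\,dt+d\tilde\beta_k,\qquad k\ge0 .
\end{equation}
This is an ordinary differential equation for $\kappa_k-\tilde\beta_k$. Solve it backwards in time from the value $-\infty$ at time $T$, and let $T\to\infty$. The solutions increase. They are bounded by the solution with $p_k$ deleted, so the limit satisfies
\begin{equation}\label{eq:noceil}
e^{\kappa_k}\le\bar T_\theta e^{\lambda_{k+1}}<\infty ,
\end{equation}
with equality for $k=0$. The value $\kappa_k(t)$ depends only on $\lambda$ after time $t$ and on the increments of $\tilde\beta_k$ after time $t$.

Fix $\varepsilon>0$ and take $|t|$ large. By \eqref{eq:reg}, on $[t,t+e^{-\varepsilon|t|}]$ the paths $\lambda_k,\lambda_{k+1},\tilde\beta_k$ have bounded oscillation, and $p_kq_k\le Ce^{\varepsilon|t|}$. When $p_k>e^{2\varepsilon|t|}$, the backward drift of $\kappa_k$ is at most $-p_k/2$. The equation $y'=-e^y/2$ brings any initial value below $\log(2/r)$ in time $r$. Hence $p_k(t)\le Ce^{2\varepsilon|t|}$, and in the same way $q_k(t)\le Ce^{2\varepsilon|t|}$. That is,
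\begin{equation}\label{eq:sand}
\lambda_{k+1}(t)-o(|t|)\le\kappa_k(t)\le\lambda_k(t)+o(|t|).
\end{equation}

By \eqref{eq:noceil} and \eqref{eq:sand}, $\kappa$ satisfies Assumption A and $\kappa_k$ has right slope $a_{k+1}$. The formula in (1) shows that $\kappa_0$ has left slope $\theta$. For $k\ge1$, \eqref{eq:sand} bounds $\kappa_k$ from above near $-\infty$. Suppose $b_k$ is finite. When $\kappa_k(t)\le(b_k+\varepsilon)t$ and $t$ is very negative, $p_k$ is exponentially small. The backward drift is then at least $-\theta-o(1)\ge-b_k-o(1)$. So $\kappa_k(t)\ge(b_k+2\varepsilon)t-C$ for $t\le0$, and $\kappa_k$ has left slope $b_k$.

\emph{Step 2: the joint density.} Fix $N$ and $t_0<t_1$. Put
\[
\Theta=\theta\sum_{k=1}^N\lambda_k-\theta\sum_{k=0}^N\kappa_k-\sum_{k=1}^Np_k-\sum_{k=0}^{N-1}q_k .
\]
The drift in \eqref{eq:fwd} is $\partial_{\lambda_k}\Theta$. The backward drift in \eqref{eq:bwd} is $\partial_{\kappa_k}\Theta$, with an extra term $q_N$ when $k=N$. In Stratonovich form, the Girsanov densities on $[t_0,t_1]$ of the forward and backward diffusions are
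\begin{align*}
\mathsf F&=\exp\Big(\int\nabla_\lambda\Theta\circ d\lambda-\frac12\int\Big[\Delta_\lambda\Theta+\sum_{k=1}^N(\theta+p_k-q_{k-1})^2\Big]dt\Big),\\
\mathsf B&=\Upsilon\exp\Big(-\int\nabla_\kappa\Theta\circ d\kappa-\frac12\int\Big[\Delta_\kappa\Theta+\sum_{k=0}^N(\theta+p_k-q_k)^2\Big]dt\Big).
\end{align*}
Here $\Upsilon$ denotes factors that depend only on $(\kappa_N,\lambda_{N+1})$. The two Laplacians are equal. Up to terms in $q_N$ alone and constants, the two sums of squares differ by $2\sum_{k=1}^N(p_kq_k-p_kq_{k-1})$. Also $p_kq_k=e^{\lambda_{k+1}-\lambda_k}$ and $p_kq_{k-1}=e^{\kappa_k-\kappa_{k-1}}$. Therefore
\begin{equation}\label{eq:dual}
e^{-\sum_{k=1}^N\int e^{\lambda_{k+1}-\lambda_k}}\,\mathsf B
=\Upsilon\,e^{\Theta(t_0)-\Theta(t_1)}\,e^{-\sum_{k=1}^N\int e^{\kappa_k-\kappa_{k-1}}}\,\mathsf F .
\end{equation}
Consider the curves $\lambda_1,\dots,\lambda_N,\kappa_0,\dots,\kappa_{N-1}$ on $(t_0,t_1)$, given everything else. By the Gibbs property of $\lambda$ and \eqref{eq:dual}, their density with respect to independent bridges is proportional to
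\begin{equation}\label{eq:joint}
e^{-\sum_{k=1}^N\int e^{\kappa_k-\kappa_{k-1}}}\,\mathsf F .
\end{equation}

\emph{Step 3: proof of (2).} Define $\beta_k$ by \eqref{eq:fwd}. Fix $k$ and $t_0$. Condition on $\kappa$, on the curves $\lambda_j$ with $j\ne k$, and on $\lambda_k$ up to time $t_0$. Let $Q$ be the conditional law of $X=\lambda_k$ after $t_0$. Let $P$ be the law of the diffusion \eqref{eq:fwd} with the same starting point. By \eqref{eq:joint}, on each interval $[t_0,T]$ the density of $Q$ with respect to $P$ is a function of $X(T)$. We show that $Q=P$.

Let $\varphi$ be a step function supported in $[t_0,t_1]$, and let $T>t_1$. Let $X'$ solve \eqref{eq:fwd} with the extra drift $\varphi$, and put $\delta=X'(T)-X(T)$. From time $T$ on, give $X'$ the extra drift $-\delta$ until the time $\sigma$ when it meets $X$. The drift in \eqref{eq:fwd} is decreasing in the position, so $|\delta|\le\int|\varphi|$ and $\sigma\le T+1$. Thus $X'(T+1)=X(T+1)$.

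For a function $F\ge0$ of the increments of $\beta_k$ on $[t_0,t_1]$, put
\[
\mathsf S_\varphi F=F\big(\beta_k+\textstyle\int\varphi\big)\,e^{-\int\varphi\,d\beta_k-\frac12\int\varphi^2}.
\]
Girsanov's theorem under $P$ gives
\begin{equation}\label{eq:merge}
Q\big[\mathsf S_\varphi F\cdot e^{\delta(\beta_k(\sigma)-\beta_k(T))-\delta^2(\sigma-T)/2}\big]=Q[F].
\end{equation}

By \eqref{eq:bwd} and \eqref{eq:noceil}, $\int_{t_1}^Tq_{k-1}\ge\theta T-\kappa_{k-1}(T)-o(T)\ge cT$ for large $T$. Here we use $\theta>a_1$. On $[t_1,T]$ the distance $|X'-X|$ decays at rate at least $cq_{k-1}$, so $|\delta|\le e^{-cT}$. On the other hand, by \eqref{eq:fwd}, \eqref{eq:sand} and Assumption A, the oscillation of $\beta_k$ on $[T,T+1]$ is at most $e^{o(T)}$. So the exponential in \eqref{eq:merge} tends to $1$ almost surely.

Fatou's lemma gives $Q[\mathsf S_\varphi F]\le Q[F]$. Since $\mathsf S_{-\varphi}\mathsf S_\varphi$ is the identity, equality holds. Taking $F=1$ shows that $\beta_k$ is a Brownian motion under $Q$. This proves (2).

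\emph{Step 4: the Gibbs property of $\kappa$.} Condition on $\lambda(t_0)$ and on $\kappa$ outside the box $\{0,\dots,N-1\}\times(t_0,t_1)$. By Step 2, the joint density of the remaining curves is \eqref{eq:joint} times a function of $(\lambda_1(t_1),\dots,\lambda_N(t_1))$. The reference measure now leaves these endpoints free. By Step 3, the conditional density of $\lambda_1,\dots,\lambda_N$ given $\kappa$ is exactly $\mathsf F$. So that function is constant. Integrating out $\lambda$ leaves the first factor of \eqref{eq:joint}, as required.

\emph{Step 5: proof of (3).} If $\theta<b_1$, then $\lambda_k(u)-\theta u-\beta_k(u)\to-\infty$ as $u\to-\infty$. Variation of constants gives \eqref{eq:kill}. Equation \eqref{eq:fwd} also gives $\int_{-\infty}^0p_k=\infty$. Let $\Delta\ge0$ be the difference between $\lambda_k$ and the minimal solution. Backwards in time, $\Delta$ grows at rate at least $p_k(e^\Delta-1)$. It would blow up in finite time unless $\Delta=0$.
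\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:1}]
Apply Lemma~\ref{lem:step} to $\lambda=\cL$. Keep the $\tilde\beta_k$ fixed and let $\theta\downarrow a_1$. The curves $\kappa_k$ increase. For $k\ge1$ they converge to solutions of \eqref{eq:bwd} with $\theta=a_1$, and these solutions satisfy \eqref{eq:sand}.

We claim that $\kappa_0\to+\infty$ locally uniformly. By concavity, $m_1(t)\ge a_1t-C$ for $t\ge0$. By Lemma~\ref{lem:reg}(1), the integral of $e^{\cL_1(t)-a_1t-\tilde\beta_0(t)}$ over $[T,T+1]$ exceeds $1$ with probability bounded below. So the integral over $[0,\infty)$ diverges with positive probability. This is a tail event, so it has probability one. The claim follows.

The Gibbs property and part (2) of Lemma~\ref{lem:step} pass to the limit. Thus $(\kappa_1,\kappa_2,\dots)$ is a tempered Gibbs ensemble, and $d\cL_1=(a_1+e^{\kappa_1-\cL_1})dt+d\beta_1$ with $\beta_1$ independent of $\kappa$. Since $b_1>a_1$, this gives $e^{\cL_1}=T_{a_1}e^{\kappa_1}$.

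The left slopes of $\kappa$ are found as in Step 1. The right slope of $\kappa_k$ is $a_{k+1}$. This follows from \eqref{eq:sand} if $a_{k+1}=a_1$, and from \eqref{eq:sand} and \eqref{eq:noceil} otherwise.

Finally, decompose the law of $\kappa$ into extremal laws $\nu$. Apply the reflection of Lemma~\ref{lem:step} to each $\nu$, with $\theta=a_1$. This gives a Gibbs law $\nu^+$ whose top curve is obtained from that of $\nu$ by the layer $T_{a_1}$. By (F3), the average of the $\nu^+$ is the law of $\cL$. Since $\cL$ is extremal, $\nu^+$ is the law of $\cL$ for almost every $\nu$. Let $\cL'$ have such a law $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:2}}
We first collect the consequences of Lemma~\ref{lem:conc}. The functions $V_M$ are locally uniformly bounded, and $\E e^{\epsilon_0|\zeta_M|}\le C$. By \eqref{eq:conc}, for each $z$ the variables $W(\rho_M,h_z)$ have uniform exponential tails once $M$ is large. Pass to a subsequence along which $V_M\to V$ and $\rho_M\to\rho$. Then $v_\rho=v$, and all exponential moments of $\rho_M$ are tight. We must show that $\rho$ is an independent translate of some $\cZ^\gamma$.

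Fix $0<\epsilon\le\min(\epsilon_0/2,1/8)$. For $\eta=\pm\epsilon$ define
\[
I(z,\eta)=-\eta^{-1}\log G_{\rho_M}(z+\eta,z).
\]
Use \eqref{eq:conc} with $\delta=8\epsilon$, together with the Cauchy--Schwarz inequality. For each fixed $z$ and all large $M$ we get
\begin{equation}\label{eq:Iv}
|I(z,\pm\epsilon)-V(z)|+|v(z)-V(z)|\le2\omega_{8\epsilon}(z)+C_\epsilon ,
\end{equation}
where $\omega$ is now computed from the limit $V$. Suppose also that $z+8\epsilon<0$ and $V(z+8\epsilon)\ge V(0)+1$. Restricting the left integral in \eqref{eq:conc} to $t>0$ gives
\begin{equation}\label{eq:Ilow}
I(z,\epsilon)\ge V(z+8\epsilon)-C_\epsilon .
\end{equation}

\subsubsection*{Inserted curves}
Choose parameters $\theta_n<\dots<\theta_1<z_1<\dots<z_d$, with $\theta_1\le\min(z_1,0)-2$ and $z_{i+1}-z_i\ge1$. Take $M$ so large that $a_1^M<\theta_n$ and $b_1^M>z_d+2$. Starting from $\cL^M$, apply Lemma~\ref{lem:step} with the parameters
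\[
z_d,\dots,z_1,\theta_1,\dots,\theta_n
\]
in this order, using fresh noise each time. The ensemble obtained after the step $\theta_j$ is \emph{level $j$}. Level $0$ is the one obtained after the step $z_1$.

At level $j$ the top $j$ curves have left slopes $\theta_j,\dots,\theta_1$. Below them are curves $Y_1^j,\dots,Y_d^j$ with left slopes $z_1,\dots,z_d$. The successive ensembles form a Markov chain. Hence the Brownian motions $\beta_k$ from all the steps leading to level $j$ are independent of each other and of level $j$.

Write $\psi_\eta(x)=\eta^{-1}\log(\Gamma(x+\eta)/\Gamma(x))$, and set
\begin{equation}\label{eq:int}
I_i^j(\eta)=I(z_i,\eta)-\sum_{l>i}\psi_{-\eta}(z_l-z_i)+\sum_{l<i}\psi_\eta(z_i-z_l)+\sum_{l\le j}\psi_\eta(z_i-\theta_l).
\end{equation}
For $K>0$ define the lines
\[
L_i^-(t)=I_i^j(\epsilon)-K+(z_i+\epsilon/2)t,\qquad
L_i^+(t)=I_i^j(-\epsilon)+K+(z_i-\epsilon/2)t .
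\]

\begin{lemma}\label{lem:gap}
Fix $j$ and $i<d$. With probability at least $1-Ce^{-\epsilon K}$, we have $Y_i^j(t)\ge L_i^-(t)$ and $Y_{i+1}^j(t)\le L_{i+1}^+(t)$ at every $t$ for which $L_i^-(t)\ge L_{i+1}^+(t)$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
\emph{Step 1: a martingale.} Let $Y=Y_i^j$ be any one of the inserted curves, and put $z=z_i$. Let $f$ and $F$ be the curves just below and just above $Y$ at level $j$. Let $\mathcal G_t$ be generated by all the other curves of level $j$ and by $Y|_{[t,\infty)}$. Write $\mathbf E_t^y$ for expectation over a Brownian path $X$ on $(-\infty,t]$ with slope $y$ and $X(t)=Y(t)$. Put
\[
w_f=e^{-\int_{-\infty}^te^{f-X}},\qquad w^F=e^{-\int_{-\infty}^te^{X-F}},\qquad w=w_fw^F .
\]

Given $\mathcal G_t$, the law of $Y$ before time $t$ is that of $X$ under $\mathbf E_t^z$, reweighted by $w$. To see this, use the Gibbs property on $[u,t]$ and let $u\to-\infty$. The bridges converge to $X$ because $Y(u)/u\to z$. The distant part of the weight is negligible because the left slopes of $f$ and $F$ differ from $z$ by at least $1$.

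By Girsanov's theorem,
\[
R_t=e^{-\eta(Y(t)-(z+\eta/2)t)}\,\frac{\mathbf E_t^{z+\eta}[w]}{\mathbf E_t^z[w]}
\]
is a continuous martingale as $t$ decreases.

\emph{Step 2: its mean.} We claim that
\begin{equation}\label{eq:ER}
\E R_t\le e^{-\eta I_i^j(\eta)} .
\end{equation}
Let $Y^*$ be the top curve just after the step $z_i$. By Lemma~\ref{lem:step}(1),
\[
Y^*(u)=h_z(u)+\log\int_u^\infty e^{-h_z}d\rho',\qquad\rho'=\bar T_{z_{i+1}}\cdots\bar T_{z_d}\rho_M .
\]
So by Girsanov's theorem, as $u\to-\infty$,
\begin{equation}\label{eq:birth}
\E e^{-\eta(Y^*(u)-(z+\eta/2)u)}=\E\Big(\int_u^\infty e^{-h_{z+\eta,z}}d\rho'\Big)^{-\eta}\longrightarrow G_{\rho'}(z+\eta,z).
\end{equation}
The convergence is monotone. For $\eta>0$ the expectations are finite. Indeed, Jensen's inequality bounds the logarithm of the integral below by $\zeta_M$ plus variables with Gaussian tails.

The curve $Y^*$ is recovered from $Y$ by applying \eqref{eq:kill} once for each parameter $\vartheta$ in $\{\theta_1,\dots,\theta_j,z_1,\dots,z_{i-1}\}$. Condition on $\mathcal G_t$ and on the Brownian motions $\beta_k$ of the curves above this one. By Lemma~\ref{lem:step}(3), this fixes the upper curves in all the killing factors. Their left slopes are at most $z-1$. The conditional expectation of the random variable on the left of \eqref{eq:birth} is
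\[
\frac{e^{-\eta(Y(t)-(z+\eta/2)t)}}{\mathbf E_t^z[w]}\ \mathbf E\big[w\,e^{-\eta(Y^*(u)-X(u))}\big].
\]
Under $\mathbf E$, the path $X$ has slope $z+\eta$ on $[u,t]$ and slope $z$ before $u$, and $Y^*$ is computed from $X$.

Let $u\to-\infty$. The part of $w$ before time $u$ and all the killing factors before time $u$ tend to $1$ in probability. Without killing, $Y^*(u)-X(u)$ is independent of $X|_{[u,t]}$. By the Burke property recalled in Appendix~\ref{app}, it is a sum of independent variables $-\log\mathrm{Gamma}(z-\vartheta)$. Fatou's lemma now gives
\[
G_{\rho'}(z+\eta,z)\ge\E R_t\prod_\vartheta\frac{\Gamma(z-\vartheta+\eta)}{\Gamma(z-\vartheta)} .
\]
Evaluating $G_{\rho'}$ by Lemma~\ref{lem:layers}(2) gives \eqref{eq:ER}.

\emph{Step 3: the first contact.} The desired inequalities hold strictly near $-\infty$. Suppose they fail, and let $\sigma$ be the first time at which one of them becomes an equality. Then $L_i^-(\sigma)\ge L_{i+1}^+(\sigma)$.

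Suppose $Y_i^j(\sigma)=L_i^-(\sigma)$. Take $Y=Y_i^j$ and $\eta=\epsilon$. By (F2), the path of slope $z+\epsilon$ reweighted by $w_f$ is stochastically below the path of slope $z$ reweighted by $w_f$. Since $w^F$ is a decreasing function of the path,
\[
\frac{\mathbf E_\sigma^{z+\epsilon}[w]}{\mathbf E_\sigma^z[w]}
\ge\frac{\mathbf E_\sigma^{z+\epsilon}[w_f]}{\mathbf E_\sigma^z[w_f]}
\ge\mathbf E_\sigma^{z+\epsilon}[w_f]
\ge\E\exp\Big(-\int_0^\infty e^{B(r)-r/2}dr\Big)=:c_0>0 .
\]
The last inequality uses $f\le L_{i+1}^+$ before time $\sigma$. Hence $\sup_tR_t\ge c_0e^{\epsilon K-\epsilon I_i^j(\epsilon)}$. By \eqref{eq:ER} and Doob's inequality, this has probability at most $e^{-\epsilon K}/c_0$.

If instead $Y_{i+1}^j(\sigma)=L_{i+1}^+(\sigma)$, argue in the same way with $Y=Y^j_{i+1}$ and $\eta=-\epsilon$, exchanging the roles of $f$ and $F$.
\end{proof}

We use this lemma in a moving frame. Replace each curve and line $Y(t)$ at level $j$ by
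\[
Y\Big(t-\sum_{l\le j}\psi'(|\theta_l|)\Big)-\sum_{l\le j}\psi(|\theta_l|).
\]
In this frame the layers $T_{\theta_l}$ become centred layers. Put $s_j=\sum_{l\le j}\theta_l^{-2}$, and suppose $|\theta_1|\ge(2+\max|z_i|)^4$. The lines keep their slopes, and the last sum in \eqref{eq:int} is replaced by
\begin{equation}\label{eq:frame}
\sum_{l\le j}\frac{\phi_{\theta_l}(z_i+\eta)-\phi_{\theta_l}(z_i)}\eta
=-\frac{s_j}2z_i^2+O\big(s_j(1+\epsilon|z_i|)\big).
\end{equation}
Given $s>0$ and $n$, we take all the $\theta_l$ extremely close to $-\sqrt{n/s}$. We choose them so close that $s_n\to s$ and that \eqref{eq:nica} holds for $\hat T_{\theta_1}\cdots\hat T_{\theta_n}\delta_0$.

\subsubsection*{Running the KPZ equation backwards}
Put $\gamma_\pm=\limsup_{z\to\pm\infty}2v(z)/z^2$. By Lemma~\ref{lem:conc}, $V\le v\le\max_\pm V(\,\cdot\pm1)+C$. So we may replace $v$ by $V$ in this definition.

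\begin{lemma}\label{lem:back}
Let $0<s<\gamma_-$. There is a random measure $\ell$, and for each rational $z$ a pair of paths $(h_z,g_z)$ independent of $\ell$, with the following properties.
\begin{enumerate}
\item $(h_z,W(\rho,h_z))\eqd(h_z,W(\ell,g_z))$.
\item The path $g_z$ has the increments of $h_z$. The variable $-g_z(0)$ has mean $sz^2/2$ and exponential tails, uniformly for bounded $s$.
\item For each $\tau$, $(h_0,-g_0(\tau))\eqd\big(h_0,W(e^{s/24}\cZ^s(\,\cdot-\tau),h_0)\big)$.
\end{enumerate}
In particular, $v(z)-sz^2/2=v_\ell(z)$ is convex.
\end{lemma}

\begin{proof}
Fix $s<s'<\gamma_-$. Let $R\to\infty$ along a sequence on which $V(-R+8\epsilon)\ge s'R^2/2$. Take
\[
d=2,\quad z_1=-R,\quad n=\lceil R^{20}\rceil,\quad K=(\log R)^2,\quad D=\sqrt R .
\]
Let $z_2\to\infty$ so slowly that $z_2$ and $I(z_2,-\epsilon)$ are at most $\log R$. Take $M$ sufficiently large in terms of $R$. Write $\theta_0=z_1$.

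Put $U_{-1}=\hat T_{z_2}\rho_M$. Up to centring, this is the exponential of the top curve after the step $z_2$. For $0\le j\le n$, let $U_j$ be the translate of $e^{Y_2^j}$ for which \eqref{eq:kill} without killing reads $U_{j-1}=\hat T_{\theta_j}U_j$. This frame differs from the moving frame by at most $1$ in time and $O(\log R)$ in height.

By \eqref{eq:Ilow} and \eqref{eq:frame}, at every level $L_1^-(0)\ge cR^2$ and $L_2^+(0)\le K+O(\log R)$. Apply Lemma~\ref{lem:gap} at all levels, and note that $ne^{-\epsilon K}\to0$. With probability tending to one, for all $0\le j\le n$,
\begin{equation}\label{eq:good}
U_j(t)\le\bar U(t):=e^{2K+(z_2-\epsilon/2)t}\qquad\text{for }t\le D+1,
\end{equation}
and the killing rate in each of the $n+1$ steps is at most $e^{-cR^2-|t|}$ for $t\le D+1$. For the killing in the step $\theta_0$ we use the direct bound $\log(\bar T_{z_2}\rho_M)(t)\le h_{z_2}(t)+W(\rho_M,h_{z_2})$.

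Let $\ell_R=U_n\one_{t\le D/2}$ and $\bT=\hat T_{\theta_0}\cdots\hat T_{\theta_n}$. They are independent. We compare $U_{-1}$ with $\bT\ell_R$ on the event above.

The value $(\hat T_{\theta_j}U)(t)$ depends only on $U$ before time $t+1$. Dropping the killing and iterating gives
\[
U_{-1}\le\bT\ell_R+\mathcal E_1\quad\text{on }(-\infty,D],\qquad
\mathcal E_1=\sum_{j=0}^n\hat T_{\theta_0}\cdots\hat T_{\theta_j}\big(\bar U\one_{(D/2,D+1]}\big).
\]
For the other direction, expand $\bT\ell_R$ as an integral over the positions at the successive levels. If all positions are at most $D$, the total killing factor is $1-o(1)$, uniformly. Therefore
\[
\bT\ell_R\le(1+o(1))U_{-1}+\mathcal E_2\quad\text{on }\R ,
\]
where $\mathcal E_2$ is the part of $\bT(\bar U\one_{t\le D/2})$ in which some position exceeds $D$.

The expectation of a product of consecutive layers of $\bT$ is convolution with a function $k$. Lemma~\ref{lem:layers}(2) with $z-z'=1$ gives $\int e^{yt}k(t)dt\le e^{C(1+y^2)}$ for $|y|\le R/2$. Each term of $\mathcal E_1\one_{t\le D/4}$ and of $\mathcal E_2$ requires a displacement of at least $D/4$. For fixed $z$ we have $\E e^{-h_z(t)}\le e^{(|z|+1)|t|}$. So Chernoff's bound with $|y|=cD$ gives
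\[
\E\int e^{-h_z}\big(\mathcal E_1\one_{t\le D/4}+\mathcal E_2\big)dt\le Cn\,e^{2K+CD\log R-cD^2}\longrightarrow0 .
\]

By Lemmas~\ref{lem:layers}(3) and~\ref{lem:test}, $(h_z,W(U_{-1},h_z))$ converges to $(h_z,W(\rho,h_z))$ for every $z$. In particular $\int_{D/4}^\infty e^{-h_z}U_{-1}\to0$ in probability. We conclude that
\[
W(U_{-1},h_z)-W(\ell_R,\bT^*h_z)\longrightarrow0\quad\text{in probability.}
\]

By Lemma~\ref{lem:layers}, $\bT^*h_z$ is tight. Hence so is $W(\ell_R,h_z)$, for every $z$. Let $\ell$ and $(h_z,g_z)$ be subsequential limits of $\ell_R$ and $(h_z,\bT^*h_z)$. Then (1) follows from Lemma~\ref{lem:test}, (2) from Lemma~\ref{lem:layers}, and (3) from \eqref{eq:nica}. Taking expectations in (1) gives the last assertion.
\end{proof}

Since $v-sz^2/2$ is convex for all $0<s<\gamma_-$, we have $\gamma_-<\infty$ and $\gamma_+\ge\gamma_-$. By reflection, $\gamma_+=\gamma_-=:\gamma$. Thus
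\begin{equation}\label{eq:r}
r(z)=v(z)-\gamma z^2/2\quad\text{is convex, and}\quad r(z)=o(z^2).
\end{equation}

\subsubsection*{The remainder is a narrow wedge}

\begin{lemma}\label{lem:affine}
The function $r$ is affine.
\end{lemma}

\begin{proof}
Suppose not. Then there is $\alpha>0$ such that $r(R)+r(-R)-2r(0)\ge2\alpha R$ for all large $R$. The convex function $V$ grows at most quadratically, so $\omega_\delta(z)\le\log2+C\delta(1+|z|)$. By \eqref{eq:Iv},
\[
|I(z,\pm\epsilon)-v(z)|\le C\epsilon|z|+C_\epsilon ,
\]
with $C$ independent of $\epsilon$.

Take $d=4$ and
\[
(z_1,z_2,z_3,z_4)=(-R,0,R,Z),\qquad s=\gamma+\frac\alpha{2R},\qquad K=\log R .
\]
We choose $\epsilon$ small, and then $R$, $Z$, $n$ and $M$ large, in this order. Put $J(z)=r(z)-\alpha z^2/(4R)$. In the moving frame at level $n$, \eqref{eq:int} and \eqref{eq:frame} give, for $i\le3$ and $|t|\le R$,
\[
L_i^\pm(t)=-\log Z+J(z_i)+z_it+O(\epsilon R)+O_\epsilon(\log R).
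\]
For the fourth line, $L_4^+(t)\le J(Z)+O(RZ)$ when $|t|\le R$. By \eqref{eq:r}, $L_4^+\le L_3^-$ on $[-R,R]$ once $Z$ is large.

Let $t_0=(J(-R)-J(R))/(2R)$. Then $t_0=o(R)$, and
\[
J(-R)-Rt_0=J(R)+Rt_0\ge J(0)+3\alpha R/4 .
\]
So on $\mathcal J=[t_0-\alpha/4,t_0+\alpha/4]$, both $L_1^-$ and $L_3^-$ exceed $L_2^++\alpha R/4$. Apply Lemma~\ref{lem:gap} to the pairs $(1,2)$ and $(3,4)$. With probability at least $1/2$,
\begin{equation}\label{eq:bad}
Y_2^n\le L_2^+\quad\text{and}\quad\min(Y_1^n,Y_3^n)\ge L_2^++\alpha R/4\qquad\text{on }\mathcal J .
\end{equation}

We show that the Gibbs property rules this out. Subtract $L_2^+$ from all curves and write $X=Y_2^n$. Let $\varphi$ be one arch of $\sin^4$, rescaled to $\mathcal J$. Then $|\varphi''|\le C\sqrt\varphi$. Replacing $X$ by $X+\varphi$ multiplies the conditional density of $X$ on $\mathcal J$ by the exponential of
\[
\int\varphi''X-\frac12\int(\varphi')^2+\int e^{Y_3^n-X}(1-e^{-\varphi})-\int e^{X-Y_1^n}(e^\varphi-1).
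\]
We have $\sqrt\varphi\,|X|\le1+2\varphi e^{|X|}$. So on the event \eqref{eq:bad}, this expression is at least
\[
-C+\big(\tfrac12e^{\alpha R/4}-C\big)\int\varphi e^{|X|}\ \ge\ ce^{\alpha R/4}-C .
\]
Hence \eqref{eq:bad} has probability at most $\exp(C-ce^{\alpha R/4})$. For large $R$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:2}]
Lemma~\ref{lem:affine} gives the assertion about $v$. If $\ell$ is a random measure and $v_\ell$ is affine, then the convex function $z\mapsto W(\ell,h_z)$ is almost surely affine. This forces $\ell$ to be a single atom $e^\xi\delta_\tau$. If $\gamma=0$, apply this to $\rho$, and we are done.

If $\gamma>0$, let $s\uparrow\gamma$ in Lemma~\ref{lem:back}. By parts (1) and (2) of that lemma, the variables $W(\ell,h_z)$ have uniform exponential tails. Take subsequential limits of $\ell$ and of the pairs $(h_z,g_z)$. Parts (1)--(3) then hold with $s=\gamma$, and $v_\ell=r$ is affine. So $\ell=e^\xi\delta_\tau$, with $(\tau,\xi)$ independent of $(h_0,g_0)$. Therefore
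\[
(h_0,W(\rho,h_0))\eqd(h_0,\xi-g_0(\tau))\eqd\big(h_0,W(e^{\xi+\gamma/24}\cZ^\gamma(\,\cdot-\tau),h_0)\big).
\]
Lemma~\ref{lem:test}(2) identifies $\rho$, after we absorb $\gamma/24$ into $\xi$.
\end{proof}

\section{Application for the O'Connell--Yor polymers}\label{sec:5}

In this section we prove Theorem~\ref{thm:exist}. Its last assertion follows once $\cL^{\bc,\gamma}$ exists. Indeed, by Theorem~\ref{thm:main}(1) and (F3), an extremal tempered ensemble with these parameters is a mixture of translates of $\cL^{\bc,\gamma}$. Being extremal, it equals one of them.

\subsection{Finitely many layers}
The KPZ line ensemble $\mathcal H$ at time $\gamma>0$ is a Gibbs ensemble with top curve $\log\cZ^\gamma$, and $\mathcal H_k(t)+t^2/(2\gamma)$ is stationary \cite{CH16,Ni}. By the ergodic theorem, $|\mathcal H_k(t)+t^2/(2\gamma)|\le|t|$ on a set of density one. By Lemma~\ref{lem:reg}, in each extremal component $\mathcal H_1+\dots+\mathcal H_k$ is within $o(|t|)$ of a concave function. Hence $\mathcal H_k(t)=-t^2/(2\gamma)+o(t^2)$. So $\mathcal H$ is tempered and has no finite slopes.

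Let $\bc=(c_1,\dots,c_M)$. Apply Lemma~\ref{lem:step} or its reflection with the parameters $c_M,\dots,c_1$, translating after each step. This gives a tempered Gibbs ensemble $\cL^{\bc,\gamma}$ with the required top curve and slopes. By \eqref{eq:sand}, its curves of large index are $-t^2/(2\gamma)+o(t^2)$.

Take an extremal component of $\cL^{\bc,\gamma}$. It has the same slopes. By Theorem~\ref{thm:main}(1) and the argument above, it is a translate of $\cL^{\bc,\gamma'}$ for some $\gamma'>0$. Comparing the curves of large index gives $\gamma'=\gamma$. So $\cL^{\bc,\gamma}$ is extremal.

\subsection{Infinitely many layers}
Let $\bc$ have infinitely many terms of each sign. Let $\cL^M$ be the extremal ensemble with list $(c_1,\dots,c_M)$ and parameter $\gamma+1/M$. By Lemmas~\ref{lem:layers} and~\ref{lem:test}, $e^{\cL_1^M}\to\cZ^{\bc,\gamma}$. By Lemma~\ref{lem:layers} and \eqref{eq:nica}, the last part of Lemma~\ref{lem:conc} applies to this family.

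For fixed $k$ and large $M$, the first $k$ slopes on each side are finite and do not depend on $M$. By concavity of the $S_j$, the means $m_k^M$ are uniformly Lipschitz. By Lemma~\ref{lem:reg}(1), the increments of each curve are tight. It remains to show that each $\cL_k^M(0)$ is tight. For $k=1$ this follows from Lemma~\ref{lem:conc}, which also gives $m_1^M(t)\le C-c|t|$.

Suppose $k\ge2$ is the first index for which tightness fails. By Lemma~\ref{lem:reg}(2), $\int\E e^{\cL_k^M-\cL_{k-1}^M}dt$ is bounded. So $\cL_k^M(0)$ is tight from above. Its law is log-concave, so along a subsequence it tends to $-\infty$ in probability. Along a further subsequence, the top $k-1$ curves converge to a limit with the Gibbs property and no curve below.

In this limit $S_{k-1}$ is affine, so $m_{k-1}=S_{k-1}-S_{k-2}$ is convex. But Lemma~\ref{lem:reg}(2) and the Lipschitz bounds give $m_{k-1}\le m_1+C\le C-c|t|$. No convex function satisfies this bound.

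So $\cL^M$ is tight. Any subsequential limit is a Gibbs ensemble with top curve $\log\cZ^{\bc,\gamma}$. It has Lipschitz means and sub-Gaussian increments, so it is tempered.\qed

\appendix
\section{Brownian queues}\label{app}

We use the Burke property of O'Connell and Yor \cite{OY}. Let $z>a$, and let $e^{h'}=T_ae^{h_z}$. Then $h'$ has the increments of $h_z$. For each $t$, the variable $e^{h_z(t)-h'(t)}$ has the law $\mathrm{Gamma}(z-a)$ and is independent of the increments of $h'$ before $t$. By induction, the variables obtained at time $t$ from successive layers are independent.

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
We have $e^{-T_a^*h}=\bar T_{-a}e^{-h}$, with the sign of the noise reversed. So the reflected Burke property applies to $T_a^*$. The path $T_a^*h_z=h_z-U$ has the increments of $h_z$. The variable $e^{-U(0)}$ has the law $\mathrm{Gamma}(z-a)$ and is independent of the increments of $T_a^*h_z$ on $[0,\infty)$. Since $\E U(0)=-\psi(z-a)$, centring gives (1).

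For (2), apply $T_a^*$ to $h_{z',z}$ and write $g=T_a^*h_{z',z}$. Then
\[
W(T_a\rho,h_{z',z})=W(\rho,g-g(0))+U(0).
\]
Weighting by $e^{(z-z')U(0)}$ changes the law of $e^{-U(0)}$ to $\mathrm{Gamma}(z'-a)$. The normalising factor is $\Gamma(z'-a)/\Gamma(z-a)$. The new law is the stationary one for the slope $z'$ of the input on $(-\infty,0]$. So under the weighted measure, $g-g(0)$ has the law of $h_{z',z}$. Hence
\[
G_{T_a\rho}(z',z)=G_\rho(z',z)\,\Gamma(z'-a)/\Gamma(z-a).
\]
Reflection gives the formula for $\bar T_b$. By Girsanov's theorem, replacing $\rho$ by $e^\xi\rho(\,\cdot-\tau)$ multiplies $G_\rho(z',z)$ by $e^{\tau(z'^2-z^2)/2-\xi(z'-z)}$. This proves (2).

For (3), write $W_{z',z}=W(\bT\delta_0,h_{z',z})$ and $W_z=W_{z,z}=-(\bT^*h_z)(0)$. Fix a small $\epsilon>0$. We have
\[
e^{W_z}\le e^{W_{z,z+\epsilon}}+e^{W_{z-\epsilon,z}},\qquad
e^{W_{z+\epsilon,z}}\le e^{W_z}+e^{W_{z+\epsilon}} .
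\]
By (2), the first inequality bounds the upper tail of $W_z$. The second bounds the lower tail of $\max(W_z,W_{z+\epsilon})$. Convexity gives $W_z\ge2W_{z+\epsilon}-W_{z+2\epsilon}$, so the lower tail of $W_z$ is bounded as well.

Suppose $\sum c_i^{-2}\to0$. By (2) with $z-z'=1$, the Laplace transform of $\E\bT\delta_0$ tends to $1$ at every point. Hence $\E e^{W_z}\to1$. Also $\E W_z\to0$ by (1). Since $e^x-1-x>0$ for $x\ne0$, it follows that $W_z\to0$ in probability. By stationarity, $\bT^*h_z-h_z\to0$ in probability at each point. Both paths have Brownian increments, so the convergence is locally uniform.
\end{proof}

\begin{thebibliography}{CH16}
\bibitem[AH]{AH} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, \emph{Invent. Math.} 243 (2026), 293--605.
\bibitem[AOW]{AOW} T. Assiotis, N. O'Connell and J. Warren, Interlacing diffusions, \emph{S\'eminaire de Probabilit\'es L}, Springer, 2019.
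\bibitem[BCF]{BCF}A. Borodin, I. Corwin and P. Ferrari, Free energy fluctuations for directed polymers in random media in $1+1$ dimension, \emph{Comm. Pure Appl. Math.} 67 (2014).
\bibitem[BP]{BP} A. Borodin and S. P\'ech\'e, Airy kernel with two sets of parameters in directed percolation and random matrix theory, \emph{J. Stat. Phys.} 132 (2008).
\bibitem[CH14]{CH14} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
\bibitem[CH16]{CH16} I. Corwin and A. Hammond, KPZ line ensemble, \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem[DS]{DS} D. Dauvergne and F. Syed, Bulk heights of the KPZ line ensemble, arXiv:2602.06876.
\bibitem[Di22]{Di22} E. Dimitrov, Characterization of $H$-Brownian Gibbsian line ensembles, \emph{Probab. Math. Phys.} 3 (2022).
\bibitem[Di24]{Di24} E. Dimitrov, Airy wanderer line ensembles, arXiv:2408.08445.
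\bibitem[Dy]{Dy} E. B. Dynkin, Sufficient statistics and extreme points, \emph{Ann. Probab.} 6 (1978).
\bibitem[EJS]{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen, Right-tail moderate deviations in the exponential last-passage percolation, arXiv:2004.04285.
\bibitem[Ge]{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.
\bibitem[Ha]{Ha} G. Harg\'e, A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces, \emph{Probab. Theory Related Fields} 130 (2004).
\bibitem[HW]{HW} I. I. Hirschman and D. V. Widder, \emph{The Convolution Transform}, Princeton University Press, 1955.
\bibitem[Ni]{Ni} M. Nica, Intermediate disorder limits for multi-layer semi-discrete directed polymers, \emph{Electron. J. Probab.} 26 (2021).
\bibitem[OC]{OC} N. O'Connell, Directed polymers and the quantum Toda lattice, \emph{Ann. Probab.} 40 (2012).
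\bibitem[OY]{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem[Ra]{Ra} E. Rains, A mean identity for longest increasing subsequence problems, arXiv:math/0004082.
\bibitem[Sc]{Sc} I. J. Schoenberg, On P\'olya frequency functions I, \emph{J. Analyse Math.} 1 (1951).
\bibitem[TV]{TV} Z. Talyig\'as and B. Vet\H o, Borodin--P\'ech\'e fluctuations of the free energy in directed random polymer models, \emph{J. Theoret. Probab.} 33 (2020).
\bibitem[Wa]{Wa} J. Warren, Dyson's Brownian motions, intertwining and interlacing, \emph{Electron. J. Probab.} 12 (2007).
\bibitem[Wu]{Wu} X. Wu, Tightness of discrete Gibbsian line ensembles with exponential interaction Hamiltonians, arXiv:1909.00946.
\bibitem[Wu2]{Wu2} X. Wu, Applications of optimal transport to Dyson Brownian motions and beyond, preprint.
\end{thebibliography}

\end{document}
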